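\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The circular Brennan conjecture]{The circular Brennan conjecture and a quantitative gap below Kraetzer's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Binder, Ivrii, Prause and Smirnov proved that the universal integral means spectrum of bounded conformal maps satisfies $B_b(t)\le t^2/4$ for real $t\in[-2,2]$. We prove that
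\[
B_b(t)\le \frac{|t|^2}{4}-c\,|t|^2|2-t|^2(2-|t|)^2
\]
for all \emph{complex} $t$ with $|t|\le2$, where $c>0$ is an absolute constant. This proves the circular Brennan conjecture of Becker and Pommerenke. It also gives the exact spectrum of maps with a $k$-quasiconformal extension for all $|t|\ge 2/k$, and it shows that Smirnov's bound $1+k^2$ for the dimension of $k$-quasicircles is not sharp for any $0<k<1$.
\end{abstract}

\maketitle

\section{Introduction}

For $\varphi$ univalent in the unit disk $\D$ and $t\in\C$, put $(\varphi')^t=\exp(t\log\varphi')$ and
\[
\beta_\varphi(t)=\limsup_{r\uparrow1}
\frac{\log\int_0^{2\pi}|\varphi'(re^{i\theta})^t|\,d\theta}{\log(1/(1-r))},
\qquad
B_b(t)=\sup_{\varphi\text{ bounded}}\beta_\varphi(t).
\]
Real exponents measure stretching near the boundary. Complex exponents measure stretching and twisting jointly.

Let $\Sigma$ be the class of univalent maps $F(\zeta)=\zeta+O(1/\zeta)$ of $\{|\zeta|>1\}$, with $\log F'(\infty)=0$. Put
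\[
I_t(F,r)=\int_0^{2\pi}|F'(re^{i\theta})^t|\,d\theta,\qquad
\beta_F(t)=\limsup_{r\downarrow1}\frac{\log I_t(F,r)}{\log(1/(r-1))}.
\]
A quasiconformal map is called $k$-quasiconformal if its Beltrami coefficient has modulus at most $k<1$. Let $B_k(t)$ be the supremum of $\beta_F(t)$ over the maps $F\in\Sigma$ with a $k$-quasiconformal extension to $\C$. A $k$-quasicircle is the image of the unit circle under a $k$-quasiconformal homeomorphism of $\C$.

\subsection{Previous results}

\emph{Real exponents.} Kraetzer \cite{Kr} conjectured that $B_b(t)=t^2/4$ on $[-2,2]$. Two preprints of OpenAI \cite{OA1,OA2} proved Brennan's conjecture, which is the case $t=-2$, and disproved Kraetzer's conjecture at $t=-1$. Binder, Ivrii, Prause and Smirnov \cite{BIPS} then proved $B_b(t)\le t^2/4$ on $[-2,2]$. They also state that the inequality is strict for $0<|t|<2$, and defer the details to a separate paper. Hedenmalm \cite{H2} developed their method to show that the maximal asymptotic variance of $\log\varphi'$ is less than $1$.

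\emph{Complex exponents.} The circular Brennan conjecture, proposed by Becker and Pommerenke \cite{BP} in 1987, asserts that $B_b(t)=1$ on the whole circle $|t|=2$; see \cite[Conjecture 1.1]{Pr}. Binder extended Kraetzer's conjecture to $B_b(t)=|t|^2/4$ for complex $|t|\le2$; see \cite{Bi,HSo}. The known upper bounds for non-real $t$ include about $0.38|t|^2$ near the origin (Hedenmalm and Shimorin \cite{HS}) and $B_b(2-q)\le1-\Re q+O(|q|^2\log(1/|q|))$ as $q\to0$ (Baranov and Hedenmalm \cite{BH}). To my knowledge, the inequality $B_b(t)\le|t|^2/4$ was not known at any non-real point of the circle $|t|=2$.

\emph{Quasidisks.} Prause and Smirnov \cite{PS} proved $B_k(t)=kt-1$ for real $t\ge2/k$. Prause \cite{Pr} extended this to a sector around the positive axis. Smirnov \cite{Sm} proved that $k$-quasicircles have dimension at most $1+k^2$, a bound conjectured to be sharp by Astala \cite{As}. Ivrii \cite{Iv}, using a theorem of Hedenmalm \cite{H1}, showed that it is not sharp for sufficiently small $k$.

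\subsection{New results}

\begin{theorem}\label{main}
There is an absolute constant $0<c<1/256$ such that the function
\[
b(t)=\begin{cases}
|t|^2/4-c\,|t|^2|2-t|^2(2-|t|)^2,&|t|\le2,\\
|t|-1,&|t|\ge2,
\end{cases}
\]
satisfies $B_b(t)\le b(t)$ for all $t\in\C$, with equality for $|t|\ge2$. Moreover, for all $t_0,\delta>0$,
\begin{equation}\label{uniform}
I_t(F,r)\le C(t_0,\delta)\,(r-1)^{-b(t)-\delta}
\qquad(F\in\Sigma,\ |t|\le t_0,\ 1<r<3/2).
\end{equation}
\end{theorem}

Thus the circular Brennan conjecture holds, and $(\varphi')^t$ is area integrable for every bounded univalent $\varphi$ and every complex $|t|<2$. The upper bound in Binder's conjecture is true, while the conjectured equality fails whenever $0<|t|<2$. For real $t$, Theorem~\ref{main} contains the strict inequality stated in \cite{BIPS} and quantifies it. For example, $\limsup_{t\to0}B_b(t)/|t|^2<1/4$. The constant $c$ is effective but very small, and I have not computed it.

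\begin{theorem}\label{quasidisk}
Let $0<k<1$ and $t\in\C$. If $|t|\ge2/k$, then $B_k(t)=k|t|-1$. If $|t|\le2/k$, then
\[
B_k(t)\le\frac{k^2|t|^2}{4}-4c\,(1-k^2)\,k^2|t|^2(2-k|t|)^2 .
\]
\end{theorem}

\begin{theorem}\label{dimension}
For every $0<k<1$, every $k$-quasicircle has Hausdorff dimension at most
\[
1+k^2-\tfrac c2\,k^2(1-k^2)^3 .
\]
\end{theorem}

Our proofs of Theorems \ref{quasidisk} and \ref{dimension} use Theorem~\ref{main} at non-real exponents even when $t$ is real.

\subsection{Method}

We follow the scheme of \cite{OA1,BIPS}: count the critical points of a superharmonic potential with signs, and integrate over the position $\xi$ of its pole. For complex $t$ the relevant potential in the half-plane is
\[
a\log y-\Re\bigl((2-t)\log(f(z)-\xi)\bigr).
\]
It is multivalued, so the Morse count of \cite{BIPS} does not apply. Each critical point has infinitely many lifts to the logarithmic cover, and only one of them has the height we need.

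The main new step, Proposition~\ref{count}, shows that the signed count keeps its sign when only these distinguished lifts are counted. It rests on a lemma about pairs of simple arcs, proved in Section~\ref{sec:arcs}. The gap comes from perturbing the potential by a local expression in $f''/f'$, an idea suggested in \cite{BIPS}. We use a different perturbation, obtained from the identity \eqref{rigid}.

\section{Two simple arcs with the same height function}\label{sec:arcs}

The proof of the next lemma combines Hopf's secant argument \cite{Ho} with the configuration space of the mountain-climbing problem \cite{Wh}. For a complex number $w$, the notation $w>0$ means that $w$ is real and positive.

\begin{lemma}\label{arcs}
Let $P,Z:[s_0,s_1]\to\C$ be smooth injective immersions with $\Im P=\Im Z=:X$. Let $\theta$ be a continuous branch of $\arg(P'/Z')$. Call $s$ \emph{marked} if $P'(s)>0$ and $\theta(s)=0$, and suppose that $X''\neq0$ at marked points. Assume one of the conditions
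\begin{itemize}
\item[(L1)] $X'(s_0)<0$, and $X(s)<X(s_0)$ for $s_0<s<s_1$;
\item[(L2)] $\Re P'(s_0)<0$, and $\Re P(s)<\Re P(s_0)$ for $s_0<s\le s_1$;
\end{itemize}
and one of the conditions
\begin{itemize}
\item[(R1)] $X'(s_1)>0$, and $X(s)<X(s_1)$ for $s_0<s<s_1$;
\item[(R2)] $\Re P'(s_1)<0$, and $\Re P(s)>\Re P(s_1)$ for $s_0\le s<s_1$.
\end{itemize}
Then $\sum_{s\text{ marked}}\sgn X''(s)\ge0$.
\end{lemma}

\begin{proof}
The marked points form a compact set of simple zeros of $X'$, so there are finitely many. On the triangle $T=\{(s,\sigma):s_0\le s\le\sigma\le s_1\}$ put
\[
P[s,\sigma]=\frac{P(\sigma)-P(s)}{\sigma-s},\qquad P[s,s]=P'(s),
\]
and define $Z[\cdot]$ and $X[\cdot]$ in the same way. The functions $P[\cdot]$ and $Z[\cdot]$ are continuous and have no zeros. Hence $\theta$ extends from the diagonal to a continuous branch $\Theta$ of $\arg(P[\cdot]/Z[\cdot])$ on $T$.

On the compact set $E_0=\{X[\cdot]=0\}$ both $P[\cdot]$ and $Z[\cdot]$ are real, so $\Theta\in\pi\mathbb Z$ there. Therefore
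\[
E=\{P[\cdot]>0,\ \Theta=0\}
\]
is open and closed in $E_0$. Choose a relatively open set $U\subset T$ containing $E$ with $\overline U\cap E_0=E$. Choose $\delta>0$ with $|X[\cdot]|>\delta$ on $\overline U\setminus U$. Define $\Phi=\exp(i\pi X[\cdot]/\delta)$ on $U\cap\{|X[\cdot]|<\delta\}$, and $\Phi=-1$ elsewhere on $T$. Then $\Phi$ is a continuous map from $T$ to the unit circle with $\Phi^{-1}(1)=E$. Its restriction to $\partial T$ has degree zero.

We compute this degree by counting preimages of $1$. Traverse $\partial T$ through the vertices $(s_0,s_0)$, $(s_1,s_1)$, $(s_0,s_1)$ in this order. The points of $E$ on the diagonal are the marked points, and each contributes $\sgn X''$.

On the side $\sigma=s_1$, condition (R1) gives $X[\cdot]>0$ except possibly at $(s_0,s_1)$, and (R2) gives $\Re P[\cdot]<0$ throughout. On the side $s=s_0$, condition (L1) gives $X[\cdot]<0$ except possibly at $(s_0,s_1)$, and (L2) gives $\Re P[\cdot]<0$ throughout. So the only other possible point of $E\cap\partial T$ is $(s_0,s_1)$. If it belongs to $E$, then (L1) and (R1) hold, $X[\cdot]$ passes from positive to negative there, and the contribution is $-1$. The sum in the lemma is therefore $0$ or $1$.
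\end{proof}

\section{The signed count for complex exponents}\label{sec:count}

Write $z=x+iy$, $\HH=\{y>0\}$, and
\[
D=2iy\,\partial_z=y(\partial_y+i\partial_x),\qquad
\bar D=y(\partial_y-i\partial_x),\qquad
y^2\Delta=\bar DD-D .
\]
In this section $f$ is univalent in a neighborhood of $\overline\HH\cup\{\infty\}$ in the sphere, with $f(z)=z+O(1)$ at infinity. We take $\log f'(\infty)=0$, and note that $\log f'$ is bounded on $\HH$. Let
\[
q\in\C\setminus\R,\qquad 0<a<\Re q,\qquad \kappa=a/q .
\]
Let $\phi$ be a smooth bounded real function on $\HH$ such that
\begin{equation}\label{admissible}
|D\phi|\le\tfrac12,\qquad |y^2\Delta\phi|\le\tfrac12,\qquad
D\phi(z)\to0\quad(z\to\infty).
\end{equation}
Put $g=a(\log y+\phi)$ and $A=1+D\phi$. Then $Dg=aA$, $\Re A>0$, $g_y>0$ and $\Delta g<0$. With $\Log$ the principal branch, define
\begin{equation}\label{LGW}
\begin{gathered}
L=\Log(i/\kappa)+\log y+\log f'-\Log A,\\
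G=f-e^L=f-\frac{iyf'}{\kappa A},\qquad
W=\exp\bigl(g-\Re(qL)\bigr).
\end{gathered}
\end{equation}
Let $J_G$ denote the Jacobian determinant of $G$.

\begin{proposition}\label{count}
For almost every $\xi\in\C$, the set $G^{-1}(\xi)$ is finite and
\[
\sum_{G(z)=\xi}W(z)\sgn J_G(z)\le0 .
\]
\end{proposition}

\begin{proof}
By Sard's theorem we may assume that $\xi\notin f(\R)$, and that $\xi$ is a regular value both of $G$ and of the map
\[
\Xi:\HH\times\R\to\C,\qquad \Xi(z,\sigma)=f(z)-e^{L(z)-\sigma}.
\]
We have $G-f=O(y)$, and $G=z-iy/\kappa+o(|z|)$ at infinity. The real-linear map $z\mapsto z-iy/\kappa$ is invertible because $\Re(1/\kappa)>1$. So $G^{-1}(\xi)$ is compact, and hence finite.

\medskip\noindent\emph{Step 1: the logarithmic cover.}
If $\xi\in f(\HH)$, let $z_\xi=f^{-1}(\xi)$, and let $V$ be the vertical ray going up from $z_\xi$. Otherwise let $V=\emptyset$, and ignore all conditions involving $z_\xi$. Put
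\[
S=\{\lambda\in\C:\ \xi+e^\lambda\in f(\HH)\}.
\]
The map $\lambda\mapsto z=f^{-1}(\xi+e^\lambda)$ makes each component of $S$ a universal cover of $\HH\setminus\{z_\xi\}$. In particular the components of $S$ are simply connected. We use $z$ as a local coordinate on $S$, and define on $S$
\[
\ell=g-\Re(q\lambda),\qquad \Lambda=L-\lambda,\qquad
\omega=e^\Lambda=\frac{iyf'}{\kappa A(f-\xi)} .
\]
The function $\ell$ is superharmonic. Since $D\lambda=2\kappa A\omega$, we have
\begin{equation}\label{basic}
D\ell=aA(1-\omega),\qquad
\ell=\log W+\Re(q\Lambda),\qquad
\Xi-\xi=e^\lambda(1-e^{\Lambda-\sigma}).
\end{equation}

Note that $G=\Xi(\cdot,0)$. By \eqref{basic}, the zeros of $\Lambda$ lie over $G^{-1}(\xi)$, and each point of $G^{-1}(\xi)$ has exactly one lift with $\Lambda=0$. This lift is a critical point of $\ell$ with critical value $\log W$. There $dG=-e^\lambda d\Lambda$, so the Jacobian of $\Lambda$ is nonzero and has the sign of $J_G$.

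At a point of $\Gamma=\{\Im\Lambda=0\}$, taking $\sigma=\Lambda$ gives $\Xi=\xi$ and $d\Xi=-e^\lambda(d\Lambda-d\sigma)$. As $\xi$ is a regular value, $d\Im\Lambda\ne0$ there. Thus $\Gamma$ is a smooth one-dimensional submanifold of $S$.

Fix $h\in\R$ that is a regular value of both $\ell$ and $\ell|_\Gamma$. Almost every $h$ has this property. We shall prove
\begin{equation}\label{level}
\sum_{G(z)=\xi,\ W(z)>e^h}\sgn J_G(z)\le0 .
\end{equation}
Integrating \eqref{level} against $e^h\,dh$ proves the proposition.

The function $(f-\xi)/(z-z_\xi)$, or $(f-\xi)/(z+i)$ if there is no $z_\xi$, is continuous and zero-free on $\overline\HH\cup\{\infty\}$. So it has a bounded logarithm. This gives two facts.
\begin{itemize}
\item[(a)] The argument of $f-\xi$ has a bounded continuous branch on $\HH\setminus V$.
\item[(b)] If $\Im\lambda$ is bounded and $z$ is bounded away from $z_\xi$ on a subset of $\{\ell\ge h\}$, then this subset is relatively compact in $S$.
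\end{itemize}
For (b), observe that $\ell=a\log y-\Re q\,\log(1+|z|)+O(1)$ on such a subset. Since $0<a<\Re q$, the inequality $\ell\ge h$ confines $z$ to a compact subset of $\HH$.

\medskip\noindent\emph{Step 2: reduction to the level set.}
Parametrize the components of $\{\ell=h\}$ as maximal solutions of
\begin{equation}\label{flow}
z'(s)=y\,\overline{A(1-\omega)} .
\end{equation}
By \eqref{basic} this vector is a positive multiple of $-i\nabla\ell$, so $\{\ell>h\}$ lies on the left. Let
\[
\mathcal M=\{\ell=h,\ \Lambda\in(-\infty,0)\},\qquad
K=\{\ell\ge h,\ \Lambda\in(-\infty,0]\}\subset\Gamma .
\]
On $K$ we have $|\omega|\le1$, which keeps $z$ away from $z_\xi$. Also $\Im\lambda=\Im L$ is bounded on $K$. By (b), $K$ is compact. It is a one-dimensional manifold whose boundary consists of $\mathcal M$ and of the zeros of $\Lambda$ with $\ell>h$. In particular $\mathcal M$ is finite.

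Orient $\Gamma$ so that $\{\Im\Lambda>0\}$ lies on its left. The derivative of a real function $\chi$ along $\Gamma$ then has the sign of $\partial(\chi,\Im\Lambda)/\partial(x,y)$. Taking $\chi=\Re\Lambda$, we see that a zero of $\Lambda$ in $K$ is a terminal point of $K$ if $J_G>0$, and an initial point if $J_G<0$. Taking $\chi=\ell$, we see that at a point of $\mathcal M$ the derivative of $\ell$ along $\Gamma$ and the derivative $(\Im\Lambda)'$ along \eqref{flow} are nonzero and have opposite signs. Such a point is therefore terminal exactly when $(\Im\Lambda)'>0$. Initial and terminal points are equal in number, so
\begin{equation}\label{balance}
\sum_{G(z)=\xi,\ W(z)>e^h}\sgn J_G(z)+\sum_{\mathcal M}\sgn(\Im\Lambda)'=0 .
\end{equation}
It remains to show that each component of $\{\ell=h\}$ makes a nonnegative contribution to the second sum.

\medskip\noindent\emph{Step 3: two embeddings of the level set.}
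On $\{\ell=h\}$ put
\[
P=iq\lambda+ih,\qquad Z=x+ig,\qquad X=g=\Im P=\Im Z .
\]
The map $P$ is injective. So is $Z$. Indeed, $Z$ determines $z$ because $g_y>0$, and distinct lifts of $z$ have distinct values of $\ell$ because $\Im q\ne0$. From \eqref{flow},
\begin{equation}\label{tangents}
P'=a|A|^2\omega(1-\bar\omega),\qquad
Z'=y\Re\bigl(A(1-\omega)\bigr)+ia|A|^2\Im\omega .
\end{equation}
Neither vanishes, since $\omega\neq0,1$ on the level set.

If $\omega$ is not real, then $1-\bar\omega$ and $Z'$ lie in the same open half-plane. If $\omega$ is real, then $(1-\bar\omega)/Z'=1/(y\Re A)>0$. Thus $(1-\bar\omega)/Z'$ omits $(-\infty,0]$, and
\[
\theta=\Im\Lambda+\Im\Log\frac{1-\bar\omega}{Z'}
\]
is a continuous branch of $\arg(P'/Z')$. By \eqref{tangents}, $P'>0$ exactly when $0<\omega<1$, and then $\theta=\Im\Lambda$. Hence the marked points in the sense of Lemma~\ref{arcs} are exactly the points of $\mathcal M$. At these points
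\[
X''=a|A|^2\,\omega\,(\Im\Lambda)'\neq0 .
\]
So it suffices to cover the marked points of each component $\gamma$ by disjoint arcs that satisfy the endpoint conditions of Lemma~\ref{arcs}.

\medskip\noindent\emph{Step 4: compact components.}
Suppose $\gamma$ is a Jordan curve. Its interior lies in $S$, and $\ell\ge h$ there by the minimum principle. Thus $\gamma$ is oriented counterclockwise, and so is $P(\gamma)$. Wherever $X$ attains its maximum on $\gamma$ we therefore have $P'<0$, so such a point is not marked.

Choose a regular value $H<\max_\gamma X$ of $X|_\gamma$ that exceeds the values of $X$ at all marked points of $\gamma$. The components of $\gamma\cap\{X\le H\}$ are arcs satisfying (L1) and (R1).

\medskip\noindent\emph{Step 5: non-compact components.}
Now suppose $\gamma$ is not compact. It is properly embedded in $S$, so at both ends it eventually leaves every compact subset of $S$. By (a) and (b), the point $z_\xi$ exists. Choose a regular value $H$ of $X|_\gamma$ that exceeds the values of $X$ at all marked points. Let $\alpha$ be a component of $\gamma\cap\{X\le H\}$. On $\alpha$ we have $y\le y_0$ for some $y_0$.

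Suppose that $\alpha$ contains an end of $\gamma$. Let $N\subset\HH$ be a small closed disk centered at $z_\xi$ on which $|\omega|>1$. Consider the compact set
\[
\partial N\ \cup\ \bigl((V\setminus N)\cap\{y\le y_0\}\bigr)\ \subset\ \HH\setminus\{z_\xi\}.
\]
Over this set the equation $\ell=h$ bounds $\Im\lambda$, because $\Im q\ne0$. So the part of the level set lying over it is compact, and the end eventually avoids it. From then on, $z(s)$ stays either in $N$ or in $\HH\setminus(N\cup V)$. In the second case $\Im\lambda$ is bounded along the end by (a), so the end is relatively compact by (b), a contradiction.

Thus $z(s)$ eventually stays in $N$, where
\[
\Re P'=a|A|^2(\Re\omega-|\omega|^2)<0 .
\]
The part of $S$ over $N$ is closed in $\C$, so $|\lambda|\to\infty$ along the end. On the other hand $\Im P=g$ is bounded on $N$. It follows that $\Re P\to-\infty$ at a forward end and $\Re P\to+\infty$ at a backward end, with $\Re P'<0$ eventually in both cases.

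Cut off every such end of $\alpha$ sufficiently far out, beyond all marked points. A cut backward end satisfies (L2), and a cut forward end satisfies (R2). An initial or terminal point of $\alpha$ at height $H$ satisfies (L1) or (R1), respectively. So Lemma~\ref{arcs} applies in all cases. The second sum in \eqref{balance} is nonnegative, which proves \eqref{level}.
\end{proof}

\section{The integral estimate}\label{sec:estimate}

\begin{proposition}\label{estimate}
If the absolute constant $c>0$ is small enough, then for every non-real $t$ with $|t|<2$,
\[
I_t(F,r)\le C(t)\,(r-1)^{-b(t)}\qquad(F\in\Sigma,\ 1<r<3/2).
\]
\end{proposition}

The proof occupies this section.

\subsection{Parameters}
Assume $0<c<1/256$ and put
\[
q=2-t,\quad \eta=c|t|^2|q|^2(2-|t|)^2,\quad
\beta=b(t)=\frac{|t|^2}4-\eta,\quad
a=\beta+1-\Re t=\frac{|q|^2}4-\eta .
\]
We have $\eta\le64c|t|^2$ and $\eta\le c|q|^2$. Hence $0<\beta<1$, $|q|^2/8\le a\le4$, and $\Re q-a=1-\beta>0$. Set $\kappa=a/q$, $m=2\kappa-1$ and $\nu=1-|m|^2$. Then
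\begin{equation}\label{nu}
1\ge\nu=\frac{4a(1-\beta)}{|q|^2}\ge\frac12\Bigl(1-\frac{|t|^2}{4}\Bigr)\ge\frac{2-|t|}4 .
\end{equation}
In particular $|m|<1$ and $|\kappa|<1$.

\subsection{Transfer to the half-plane}
Let $\zeta(\cdot)$ be the inverse of the map $\zeta\mapsto\zeta+1/\zeta$ from $\{|\zeta|>1\}$ onto $\C\setminus[-2,2]$. For $F\in\Sigma$ and $0<\rho\le1$ put
\[
f(z)=F(\zeta(z+i\rho)),\qquad Q=[-3,3]\times(0,1].
\]
This $f$ satisfies the assumptions of Section~\ref{sec:count}. For $n\ge1$ let $u_n=(2iy)^n(\log f')^{(n)}$, and write $u=u_1$.

We use two classical facts about $\Sigma$; see \cite{Po}. First, the omitted set of $F$ lies in the disk of radius $2$ about the origin, so $|F(\zeta)-\zeta|\le3$ by the maximum principle. Second, Goluzin's inequality states that
\begin{equation}\label{goluzin}
|\log F'(\zeta)|\le-\log(1-|\zeta|^{-2}).
\end{equation}
The following bounds hold with absolute constants $C_n$.
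\begin{itemize}
\item[(i)] $|f(z)-z|\le5$ on $\HH$, and hence $y|f'-1|\le5$.
\item[(ii)] $|(\log f')^{(n)}(z)|\le C_n(1+|z|)^{-n-2}$ on the closure of $\HH\setminus Q$, for $n\ge0$.
\item[(iii)] $|u_n(z)|\le C_n(1+|z|)^{-2}$ on $\HH$, for $n\ge1$.
\end{itemize}
In (ii) the point $z+i\rho$ has distance at least $1$ from $[-2,2]$, so the bound follows from \eqref{goluzin} and Cauchy's estimates. Off $Q$, (iii) follows from (ii). On $Q$ it follows from Koebe's bound $y|f''/f'|\le3$ and Cauchy's estimates.

Let $\mathcal A$ be the algebra of polynomials in the $u_n$ and $\bar u_n$. It is stable under $D$ and $\bar D$, because
\begin{equation}\label{rules}
Du_n=nu_n+u_{n+1},\qquad \bar Du_n=nu_n .
\end{equation}
Define
\[
d\mu=y^{\beta-1}|(f')^t|\,dx\,dy,\qquad \av R=\int_QR\,d\mu,\qquad M=\av1 .
\]
The number $M$ is finite because $\rho>0$ and $\beta>0$. In the rest of this section, implied constants may depend on $t$ and $c$, but \emph{not on $F$ or $\rho$}. Our aim is to prove that $M=O(1)$.

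\subsection{Integration by parts}
For $R\in\mathcal A$ put
\[
D^*R=-DR-(\beta+tu/2)R,\qquad \bar D^*R=-\bar DR-(\beta+\overline{tu}/2)R .
\]
Then $(D^*R)\,d\mu=-2i\,\partial_z\bigl(y^\beta|(f')^t|R\bigr)\,dx\,dy$. When we integrate over $Q$, the boundary term on the real axis vanishes because $\beta>0$. The other three sides contribute $O(1)$ by (ii) and (iii). Thus $\av{D^*R}=O(1)$ for each fixed polynomial $R$. Applying this to products, and conjugating, we obtain
\begin{equation}\label{parts}
\av{R_1DR_2}=\av{R_2D^*R_1}+O(1),\qquad
\av{R_1\bar DR_2}=\av{R_2\bar D^*R_1}+O(1).
\end{equation}
The cases $R=1$ and $R=\bar u$, for which $D\bar u=\bar u$, give
\[
\av u=-\frac{2\beta}tM+O(1),\qquad
\av{|u|^2}=\frac{4\beta(\beta+1)}{|t|^2}M+O(1).
\]
Put $v=u-m$ and $j=|v|^2-1$. Then
\begin{equation}\label{mean}
\av j=\Bigl(\frac{4\beta}{|t|^2}-1+\Bigl|m+\frac{2\beta}t\Bigr|^2\Bigr)M+O(1)
\ \ge\ -\frac{4\eta}{|t|^2}M-O(1).
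\end{equation}

\subsection{Choice of the perturbation}
Let $w=Du+v$. By \eqref{rules}, $\bar Dw=2Du=2(w-v)$. Hence
\[
Dj=\bar vw+\bar mv,\qquad
\bar DDj=(\bar w-\bar v)w+2\bar v(w-v)+\bar m(v+m).
\]
Subtracting gives $y^2\Delta j=|w|^2-2|v|^2+|m|^2$. Multiply this by $|v|^2=1+j$ and substitute $\bar vw=Dj-\bar mv$. We obtain
\[
(1+j)\,y^2\Delta j=|Dj|^2-2\Re(m\bar v\,Dj)-2(1+j)(\nu+j),
\]
or equivalently
\begin{equation}\label{rigid}
2\nu=\Re\Bigl[(\bar Dj-2m\bar v+1+j)\,Dj-(1+j)\,\bar DDj\Bigr]-2j(1+\nu+j).
\end{equation}
Every term on the right contains $j$ or a derivative of $j$ as a factor. Define the real element of $\mathcal A$
\[
\psi=\Re D^*\bigl(\bar Dj-2m\bar v+1+j-\bar D^*(1+j)\bigr)-2(1+\nu+j).
\]
Integrating \eqref{rigid} and using \eqref{parts}, we get
\begin{equation}\label{correlation}
\av{\psi j}=2\nu M+O(1).
\end{equation}

The function $\psi$ is a fixed polynomial in the bounded parameters $t,m,\beta$, finitely many $u_n$, and their conjugates. By (iii) and \eqref{rules}, $\psi$ and its first and second derivatives with respect to $D$ and $\bar D$ are bounded by absolute constants, which do not depend on $c$. The polynomial $D\psi$ has no constant term, so $|D\psi|\le C(1+|z|)^{-2}$. Hence there is an absolute $\varepsilon_0\in(0,1]$ such that $\phi=\varepsilon\psi$ satisfies \eqref{admissible} for $0\le\varepsilon\le\varepsilon_0$.

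From now on $g,A,L,G,W$ are those of Section~\ref{sec:count} for $\phi=\varepsilon\psi$. All estimates are uniform in $\varepsilon\in[0,\varepsilon_0]$.

\subsection{The signed area inequality}
From \eqref{LGW},
\[
DG=-e^L\Bigl(u+1-2\kappa A-\frac{DA}A\Bigr),\qquad
\bar DG=-e^L\Bigl(1-\frac{\bar DA}A\Bigr).
\]
Since $4y^2J_G=|DG|^2-|\bar DG|^2$ and $a-2+\Re t=\beta-1$, it follows that
\begin{equation}\label{density}
WJ_G\,dx\,dy=\tfrac14\bigl|(i/\kappa)^t\bigr|\;j_\varepsilon\,d\mu,
\end{equation}
where
\[
j_\varepsilon=e^{a\varepsilon\psi}\,|A^{-t}|
\Bigl(\Bigl|u+1-2\kappa A-\frac{DA}A\Bigr|^2-\Bigl|1-\frac{\bar DA}A\Bigr|^2\Bigr),
\qquad A=1+\varepsilon D\psi .
\]
We have $j_0=j$. All quantities in this formula are bounded by absolute constants, and $|A-1|\le1/2$. So $j_\varepsilon$ and $\partial_\varepsilon j_\varepsilon$ are bounded by absolute constants. Thus there is an absolute $C_*\ge1/\varepsilon_0$, independent of $c$, with
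\begin{equation}\label{lipschitz}
|\psi\,(j_\varepsilon-j)|\le2C_*\varepsilon\qquad(0\le\varepsilon\le\varepsilon_0).
\end{equation}

By (i) and the decay of $D\psi$,
\[
G-\Bigl(z-\frac{iy}\kappa\Bigr)=(f-z)-\frac{iy\,(f'-A)}{\kappa A}=O(1)\quad\text{on }\HH .
\]
The map $z\mapsto z-iy/\kappa$ is real-linear and invertible. So there are radii $r_1,r_2$, independent of $F,\rho,\varepsilon$, such that
\[
Q\subset\{|G|<r_1\}\subset\{|z|<r_2\}.
\]
The density \eqref{density} is absolutely integrable on $\{|G|<r_1\}$. The area formula and Proposition~\ref{count} give
\[
\int_{|G|<r_1}WJ_G\,dx\,dy=\int_{|\xi|<r_1}\ \sum_{G(z)=\xi}W(z)\sgn J_G(z)\;d^2\xi\le0 .
\]
By (ii), the part of $\HH\cap\{|z|<r_2\}$ outside $Q$ has $\mu$-measure $O(1)$. Therefore
\begin{equation}\label{upper}
\av{j_\varepsilon}\le O(1).
\end{equation}

\subsection{The first variation}
We claim that
\begin{equation}\label{variation}
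\frac d{d\varepsilon}\av{j_\varepsilon}=a\av{\psi j_\varepsilon}+O(1).
\end{equation}
Let $d$ be the differential in the variables $(x,y,\varepsilon)$. We have $qe^{-L}df=2g_z\,dz$ and $dL=e^{-L}(df-dG)$. Hence
\begin{equation}\label{dW}
d\log W=dg-\Re(q\,dL)=a\psi\,d\varepsilon+\Re\bigl(qe^{-L}dG\bigr).
\end{equation}
Write $[p_1,p_2]=\Im(\bar p_1p_2)$, so that $J_G=[G_x,G_y]$, and let a dot denote $\partial_\varepsilon$. We use the identities
\[
\dot J_G=\partial_x[\dot G,G_y]+\partial_y[G_x,\dot G],\qquad
J_G\,\dot G=[\dot G,G_y]\,G_x+[G_x,\dot G]\,G_y ,
\]
the second of which is Cramer's rule. Together with \eqref{dW} they give
\[
\partial_\varepsilon(WJ_G)=a\psi\,WJ_G+\partial_x\bigl(W[\dot G,G_y]\bigr)+\partial_y\bigl(W[G_x,\dot G]\bigr).
\]
Now $W=O(y^{\beta-1}|(f')^{-q}|)$, $\dot G=O(y|f'|)$ and $\nabla G=O(|f'|)$. So both fluxes are $O(y^\beta|(f')^t|)$. They vanish on the real axis, and by (ii) they are $O(1)$ on the other sides of $Q$. Integrating over $Q$ proves \eqref{variation}.

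\subsection{End of the proof of Proposition~\ref{estimate}}
By \eqref{correlation}, \eqref{lipschitz} and \eqref{variation},
\[
\frac d{d\varepsilon}\av{j_\varepsilon}\ge2a(\nu-C_*\varepsilon)M-O(1).
\]
Integrate from $0$ to $\varepsilon=\nu/C_*\le\varepsilon_0$. Using \eqref{mean}, \eqref{nu} and $a\ge|q|^2/8$, we get
\[
\av{j_\varepsilon}\ge\Bigl(\frac{a\nu^2}{C_*}-\frac{4\eta}{|t|^2}\Bigr)M-O(1)
\ge|q|^2(2-|t|)^2\Bigl(\frac1{128C_*}-4c\Bigr)M-O(1).
\]
Fix $c=1/(1024C_*)$. The coefficient of $M$ is then positive, and \eqref{upper} gives $M=O(1)$.

Let $\rho\downarrow0$. By Fatou's lemma,
\[
\int_Qy^{\beta-1}\bigl|((F\circ\zeta)')^t\bigr|\,dx\,dy\le C(t)\qquad(F\in\Sigma).
\]
The map $z=\zeta+1/\zeta$ sends the sector $1<|\zeta|<3/2$, $|\arg\zeta-\pi/2|\le\pi/4$ into $Q$. On this sector $y\asymp|\zeta|-1$, and $\log(dz/d\zeta)$ is bounded. Changing variables and applying the bound to the four rotations $i^{-n}F(i^n\zeta)$, we obtain
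\[
\int_1^{3/2}(r-1)^{\beta-1}I_t(F,r)\,dr\le C(t).
\]
The function $|(F')^t|$ is subharmonic in $\{|\zeta|>1\}\cup\{\infty\}$, so $I_t(F,r)$ is nonincreasing in $r$. Hence $I_t(F,r)(r-1)^\beta/\beta\le C(t)$. \qed

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
For $1<r<3/2$, inequality \eqref{goluzin} gives $|\log F'|\le\log\frac1{r-1}$ on $|\zeta|=r$. Thus
\[
I_t(F,r)\le(r-1)^{-|t-t'|}I_{t'}(F,r).
\]
For each $t\in\C$ there is a non-real $t'$ with $|t'|<2$ and $b(t')+|t-t'|<b(t)+\delta$. Indeed, take $t'$ near $t$ if $|t|\le2$, and near $2t/|t|$ otherwise. This condition is open in $t$, so finitely many $t'$ serve for all $|t|\le t_0$. Proposition~\ref{estimate} now gives \eqref{uniform}.

Let $\varphi$ be bounded and univalent in $\D$. We may assume that $\varphi(0)=0$ and $\varphi'(0)=1$. For a suitable constant, $F(\zeta)=1/\varphi(1/\zeta)+\mathrm{const}$ belongs to $\Sigma$, and
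\[
\log\varphi'(z)=\log F'(1/z)+2\log(\varphi(z)/z).
\]
The function $\log(\varphi(z)/z)$ has finite Dirichlet integral, because $\varphi(\D)$ has finite area and $|\varphi|$ is bounded below away from the origin. By the Cauchy--Schwarz inequality for its Taylor series, it is $O\bigl(\sqrt{\log(1/(1-|z|))}\bigr)$ as $|z|\to1$. Hence $\beta_\varphi(t)=\beta_F(t)\le b(t)$.

The lower bound comes from the classical spirals. If $|\sigma|<1$, then $\Re\frac1{1+\sigma}>\frac12$, so $w\mapsto w^{1+\sigma}$ is univalent in the right half-plane. Thus $\varphi(z)=(1-z)^{1+\sigma}$ is bounded and univalent in $\D$. For $\sigma=-k\bar t/|t|$ with $0<k<1$ we have $|(\varphi')^t|\asymp|1-z|^{-k|t|}$, so $\beta_\varphi(t)\ge k|t|-1$. Letting $k\uparrow1$ gives $B_b(t)\ge|t|-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quasidisk}]
We use the known device of varying the exponent along a holomorphic motion; see \cite{Pr} and the references there. The standard facts on quasiconformal maps used below can be found in \cite{AIM}.

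Let $F\in\Sigma$ have a $k$-quasiconformal extension with Beltrami coefficient $\mu_F$. For $\lambda\in\D$, let $F_\lambda\in\Sigma$ be the principal solution of the Beltrami equation with coefficient $\lambda\mu_F/k$. Then $F_k=F$, $F_0$ is the identity, and $\log F_\lambda'(\zeta)$ is holomorphic in $\lambda$. So $\lambda^{-1}\log F_\lambda'(\zeta)$ is holomorphic in $\D$. It follows that
\[
\lambda\longmapsto\log\int_0^{2\pi}\Bigl|\exp\Bigl(\frac{kt}\lambda\log F'_\lambda(re^{i\theta})\Bigr)\Bigr|\,d\theta
\]
is subharmonic. Its value at $\lambda=k$ is $\log I_t(F,r)$.

Bound this value by the Poisson integral over $|\lambda|=\rho$, where $k<\rho<1$, and apply \eqref{uniform} on that circle. Letting first $r\downarrow1$, and then $\delta\downarrow0$ and $\rho\uparrow1$, we get
\[
\beta_F(t)\le\int_{|\lambda|=1}b(kt/\lambda)\,dp(\lambda),
\]
where $p$ is harmonic measure in $\D$ at the point $k$. If $k|t|\ge2$, the integrand equals $k|t|-1$. If $k|t|\le2$, the stated bound follows from
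\[
\int|2-kt/\lambda|^2\,dp=4+k^2|t|^2-4k^2\Re t=4(1-k^2)+k^2|2-t|^2\ge4(1-k^2).
\]

For the lower bound put $w=(\zeta-1)/(\zeta+1)$, and consider the maps
\[
\zeta\longmapsto(1+\sigma)\frac{1+w^{1+\sigma}}{1-w^{1+\sigma}},\qquad\sigma\in\D .
\]
They belong to $\Sigma$, depend holomorphically on $\sigma$, and reduce to the identity at $\sigma=0$. By S\l odkowski's theorem this holomorphic motion extends to the plane, so each map has a $|\sigma|$-quasiconformal extension. For $\sigma=-k\bar t/|t|$, the $t$-th power of the derivative has modulus comparable to $|\zeta-1|^{-k|t|}$ near $\zeta=1$. Hence $B_k(t)\ge k|t|-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dimension}]
Let $\Phi$ be a $k$-quasiconformal homeomorphism of $\C$. Let $\Psi$ be a $k$-quasiconformal map that fixes $0$ and $\infty$, is symmetric in the unit circle, and has the same Beltrami coefficient as $\Phi$ in $\{|\zeta|>1\}$. After an affine normalization, $F=\Phi\circ\Psi^{-1}$ belongs to $\Sigma$. It is $k_1$-quasiconformal with $k_1=2k/(1+k^2)$, and it maps the unit circle onto a similar copy of the given quasicircle.

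Put $\epsilon=\frac c2k^2(1-k^2)^3$ and $d=1+k^2-\epsilon$. Then
\[
k\le k_1d\le2k,\qquad 2-k_1d\ge1-k^2,\qquad 4(1-k_1^2)\ge(1-k^2)^2 .
\]
So Theorem~\ref{quasidisk} gives
\[
\beta_F(d)\le\frac{k_1^2d^2}4-ck^2(1-k^2)^4=\frac{k_1^2d^2}4-2\epsilon(1-k^2).
\]
On the other hand,
\[
\frac{k_1^2d^2}4-(d-1)=\epsilon\,\frac{1-k^2}{1+k^2}+\frac{k^2\epsilon^2}{(1+k^2)^2}\le\frac54\,\epsilon(1-k^2).
\]
Hence $\beta_F(d)<d-1$.

Divide the unit circle into $n$ equal arcs $\alpha_1,\dots,\alpha_n$. By quasisymmetry of $F$ and Koebe's distortion theorem,
\[
\operatorname{diam}F(\alpha_l)\le Cn^{-1}\bigl|F'((1+1/n)\zeta)\bigr|\qquad\text{for all }\zeta\in\alpha_l .
\]
Therefore
\[
\sum_l\bigl(\operatorname{diam}F(\alpha_l)\bigr)^d\le C\,n^{1-d}I_d(F,1+1/n)\longrightarrow0,
\]
and the quasicircle has Hausdorff dimension at most $d$.
\end{proof}

\end{document}
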